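\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[definition]{Example}
\newtheorem{remark}[definition]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Lk}{\operatorname{Lk}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}
\title{PIECEWISE FLAT APPROXIMATION OF THE HIRZEBRUCH FORMS\\ AND OF THE ETA INVARIANT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cheeger's formula represents the $L$-classes of a piecewise flat manifold by cycles whose coefficients are the eta invariants of the links. We prove that along fat triangulations of mesh $h$ of a closed oriented Riemannian manifold these cycles converge to the Hirzebruch forms, with error $O(h)$, in every dimension and degree. This is the counterpart for Pontryagin classes of the theorem of Cheeger, M\"uller and Schrader. We also prove that the eta invariant of the piecewise flat metric converges at the same rate. Both results come from a Getzler filtration of Volterra operators.
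\end{abstract}

\maketitle

The characteristic classes of a Riemannian manifold are represented by polynomials in its curvature. On a piecewise flat manifold the role of these polynomials is played by invariants of the links of the simplices. For the scalar curvature these are Regge's angle defects~\cite{Re}. For the Gauss-Bonnet form and the other Lipschitz-Killing curvatures they are combinations of dihedral angles. Cheeger, M\"uller and Schrader~\cite{CMS} proved that the two descriptions match: along fat triangulations of mesh $h\to0$ the piecewise flat curvatures converge, as measures, to the smooth ones (see~\cite{GN} for recent work on the scalar curvature).

For the Pontryagin classes the piecewise flat formula is due to Cheeger~\cite{Ch} (see~\cite{Ga} for a survey of combinatorial formulas). The class $L_k$ is dual to the cycle
\[
c_k(K)=\sum_{\operatorname{codim}\sigma=4k}\eta(\Lk\sigma)\,\sigma ,
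\]
where $\eta(\Lk\sigma)$ is the eta invariant of the link, a piecewise spherical sphere. The theorem of~\cite{CMS} does not cover these cycles. Its proof relies on explicit variation formulas for angles, whereas $\eta(\Lk\sigma)$ is a global spectral invariant of a singular space. To our knowledge, the question whether $c_k(K)$ converges to the Hirzebruch form $L_k(R)$ has not been answered in any dimension. Even the size of the coefficients is an issue: the links are within $O(h^2)$ of round spheres, but to bound the mass of the cycle one needs $\eta(\Lk\sigma)=O(h^{4k})$.

In this paper we prove this bound (Proposition~\ref{prop:size}) and answer the question in the affirmative, in all dimensions and degrees and with an error $O(h)$ (Theorem~\ref{thm:cycles}). In dimension $4k-1$ we show that the eta invariant of the piecewise flat manifold itself converges to that of the smooth manifold (Theorem~\ref{thm:eta}).

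The main tool comes from Ponge's proof of the local index formula~\cite{Po}. There Getzler's rescaling~\cite{Ge} becomes a filtration on the Volterra operators of Greiner~\cite{Gr}, and the cancellations in the supertrace are read off from inequalities between orders. We use the same device, but we weigh the Clifford variables against the amplitude of a perturbation of the flat metric instead of against time. The resulting estimate involves no derivative of the metric, and so it holds for measurable metrics: within $\eps$ of a flat metric the index density in dimension $n$ is $O(\eps^{n/2})$ (Theorem~\ref{thm:main-estimate}). This allows us to pass from the smooth metric to the piecewise flat one a simplex at a time.

Index theory for measurable metrics goes back to Teleman~\cite{Te} and Hilsum~\cite{Hi}. It was used in~\cite{CST} and, together with finite propagation speed~\cite{CGT}, in~\cite{MW} to obtain local representatives of the Pontryagin classes. Those results identify cohomology classes, while we need to compare representatives.

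The first two sections are analytic: Section~\ref{sec:signature} sets up the signature operator of a measurable metric and Section~\ref{sec:getzler} contains the main estimate. In Section~\ref{sec:cheeger} we recall Cheeger's cycles and bound their coefficients. Their convergence is proved in Section~\ref{sec:cycles} and that of the eta invariant in Section~\ref{sec:eta}.

\section{The signature operator of a measurable metric}\label{sec:signature}

In this section we gather what we need about the operator of~\cite{Te} and~\cite{Hi}.

Let $(M^n,g)$ be a closed oriented Riemannian manifold and set $N=\lceil n/2\rceil$. By \emph{data} on $M$ we mean a pair $\bd=(g',a)$, where $g'$ is a measurable metric with $\frac12g\le g'\le\frac32g$ and $a$ is a bounded measurable real $1$-form. We give the exterior derivative $d$ on $L^2$ forms its maximal domain. It does not depend on $g'$ and it commutes with bi-Lipschitz maps. Using $g'$ to define adjoints, contractions and oriented orthonormal coframes, we put
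\begin{equation}
D=d+d^*+ic(a),\qquad c(\xi)=\xi\wedge{}-\xi\,\llcorner\,,\qquad \Gamma=i^{N}c(e^1)\cdots c(e^n).
\end{equation}
The operator $D$ is selfadjoint. The involution $\Gamma$ anticommutes with $D$ if $n$ is even and commutes with it if $n$ is odd. For a real Lipschitz function $f$ we have $[D,f]=c(df)$, and conjugation by $e^{if}$ is a gauge transformation which replaces $a$ by $a+df$.

The inner product of $g'$ is $\langle Bu,v\rangle$, where $\langle\,,\rangle$ is that of $g$ and $B$ is a bundle endomorphism. We use $B^{1/2}$ to regard all operators as acting on one Hilbert space, with Schatten classes $\mathcal L^p$.

\begin{lemma}\label{lem:smooth}
Let $\chi\in\mathcal S(\R)$. Then $\chi(D)$ is trace class, and the following hold.\smallskip

1) The map $\bd\mapsto\chi(D)$ is smooth from $L^\infty$ to $\mathcal L^1$. This map and each of its derivatives are bounded as long as $\|a\|_\infty$ is.\smallskip

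2) It is continuous along bounded sequences of data which converge almost everywhere.\smallskip

3) For $a=0$ the nonzero eigenvalues of $D$ stay away from $0$, uniformly in $g'$.
\end{lemma}
\begin{proof}
The range $E$ and the kernel $F$ of $d$ are closed and independent of the data. If $P_Y$ is the $g$-orthogonal projection onto a closed subspace $Y$, the $g'$-orthogonal one is $\Pi_Y=(P_YB|_Y)^{-1}P_YB$. Let $G$ be the partial inverse of $d$ and $P_0$ the harmonic projection for the smooth metric $g$. Both lie in $\mathcal L^{n+1}$. The corresponding operators for $g'$ are
\[
G'=(1-\Pi_F)G\,\Pi_E,\qquad \Pi_0=(1-\Pi_E)P_0\Pi_F .
\]
Thus $T=G'+G'^*+\Pi_0$ is the inverse of $d+d^*+\Pi_0$. It is uniformly bounded, which gives 3). With $V=ic(a)-\Pi_0-i$ we have
\[
S:=(D-i)^{-1}=T(1+VT)^{-1},\qquad (1+VT)^{-1}=1-VS,\qquad \|S\|\le1 .
\]
Hence $S$, as a map into $\mathcal L^{n+1}$, has property 1). It also has property 2). Indeed, convergence almost everywhere makes $B^{\pm1/2}$, $c(a)$, the projections and their adjoints converge strongly. So $T$ and $VT$ converge in $\mathcal L^{n+1}$.

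Finally, the Cayley transform $W=1+2iS$ is unitary, and $\chi(D)=S^{n+1}\sum_{l\in\mathbb Z}b_lW^l$ with rapidly decreasing coefficients $b_l$. As the derivatives of $W^l$ grow polynomially with $l$, the lemma follows.
\end{proof}

Fix an even Schwartz function $\phi$ and an odd one $\psi$, both real and with Fourier transform supported in $[-1,1]$, such that $\phi(0)=1$ and $\int_0^\infty\psi(x)\frac{dx}x=\frac12$. We define integrable forms $\rho[\chi]$ of degree $n$ and, for $n$ even and $s>0$, $\vartheta_s$ of degree $n-1$ by
\begin{equation}
\int f\rho[\chi]=\Tr\big(\Gamma f\chi(D)\big),\qquad \int b\wedge\vartheta_s=\tfrac12\Tr\big(\Gamma c(b)\phi'(sD)\big).
\end{equation}
Here $f$ is a bounded function and $b$ a bounded $1$-form. We write $\rho_s=\rho[\phi(s\,\cdot)]$ if $n$ is even and $\rho_s=\rho[\psi(s\,\cdot)]$ if $n$ is odd.

\begin{lemma}\label{lem:basic}
Assume that $\hat\chi$ is supported in $[-s,s]$.\smallskip

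1) Near a point $y$ the forms $\rho[\chi]$ and $\vartheta_s$ depend only on the data in the ball $B(y,3s)$. They are gauge invariant, and they are natural under isometries of the data, including those which reverse the orientation.\smallskip

2) Suppose that this ball \emph{splits off a line}, i.e. it is isometric to an open subset of a product $\R\times Y$ with $a$ pulled back from $Y$. Then $\rho[\chi]=0$ near $y$.\smallskip

3) If $n$ is even, then $\partial_s\rho_s=d\vartheta_s$, and $\int_M\rho_s$ does not depend on the data.\smallskip

4) If $n$ is even and the data are smooth, then locally uniformly
\[
\lim_{s\to0}\rho_s=[L(R)\wedge e^{\omega}]^{(n)},\qquad \omega=-\tfrac1\pi\,da,
\]
where $L(R)=\sum L_k(R)$ is the total Hirzebruch form of the metric.
\end{lemma}
\begin{proof}
Since $[D,f]=c(df)$, the group $e^{iuD}$ propagates with speed at most $\sqrt2$ for the metric $g$. This gives locality. Reversing the orientation changes the sign of both $\Gamma$ and the integral, and 1) follows. A form of top degree which is invariant under the translations and reflections of the line vanishes, whence 2).

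For $n$ even we have $\Tr(\Gamma[D,f]\phi'(sD))=-2\Tr(\Gamma fD\phi'(sD))$, which is the first claim in 3). By the McKean-Singer argument $\int_M\rho_s$ is an integer. It is continuous on the convex set of data, hence constant.

For smooth data $\phi(sD)$ has an expansion on the diagonal whose terms are $s^{2l-n}$ times the heat coefficients, multiplied by constants (cf.~\cite{DG}). The constant for $2l=n$ is $\phi(0)$. So 4) is the local index theorem for the twisted signature operator~\cite[Chap.~4]{BGV}.
\end{proof}

By 1) these forms also make sense for data on $\R^n$, or on an open subset of it, since a ball can be transplanted to a flat torus.

\section{Getzler orders and the size of the index density}\label{sec:getzler}

In this section we bound the forms $\rho_s$ and $\vartheta_s$ in terms of the uniform distance to the flat data. Let $\delta$ be the Euclidean metric. We identify data on the ball $B(0,4s)\subset\R^n$ with the pair $(g'-\delta,a)$, and we set
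\[
\|\bd\|_s=\|g'-\delta\|_\infty+s\|a\|_\infty .
\]

\begin{theorem}\label{thm:main-estimate}
There is a constant $C$, depending only on $n$, $\phi$ and $\psi$, such that whenever $\|\bd\|_s,\|\bd'\|_s\le\eps\le\frac12$ we have
\begin{equation}\label{eq:main-estimate}
\int_{B(0,s)}|\rho_s(\bd)|\le C\eps^N,\qquad
\int_{B(0,s)}|\rho_s(\bd)-\rho_s(\bd')|\le C\eps^{N-1}\|\bd-\bd'\|_s .
\end{equation}
For $n$ even the same estimates hold for $\vartheta_s$.
\end{theorem}

We first look at smooth perturbations. Let $\gamma$ be a symmetric $2$-tensor and $a$ a real $1$-form on $\R^n$, both smooth and compactly supported, and consider the data $(\delta+z\gamma,za)$ for small $z$. We trivialize the forms by the orthonormal frame $e_j=(\delta+z\gamma)^{-1/2}\partial_j$. Then $c_j=c(e^j)$ and $\hat c_j=e^j\wedge{}+e^j\llcorner$ are constant matrices. The monomials $c_I\hat c_J$ form a basis of the endomorphisms, and all of them but $1$ are traceless. We call $|I|$ the \emph{Clifford degree} of $c_I\hat c_J$. Thus
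\begin{equation}\label{eq:trace}
\tr(\Gamma A)=0\quad\text{if $A$ has Clifford degree}<n .
\end{equation}

\begin{definition}
A formal series $\sum_{l\ge0}z^lA_l$ of matrices, or of operators with matrix coefficients, has Getzler order $\le m$ if each $A_l$ has Clifford degree $\le m+2l$.
\end{definition}

In other words $\deg c_j=1$ and $\deg z=-2$, while the coordinates, the derivatives and the $\hat c_j$ have degree $0$. Orders add under composition. We write $O_G(m)$ for a series of Getzler order $\le m$.

\begin{lemma}\label{lem:orders}
For all $t>0$ and $y\in\R^n$ the Taylor series at $z=0$ of the kernels satisfy
\[
e^{-tD^2}(y,y)=O_G(0),\qquad (De^{-tD^2})(y,y)=O_G(-1).
\]
\end{lemma}
\begin{proof}
We have $D=\sum c_j\nabla_j$, where
\[
\nabla_j=e_j+\tfrac14\sum\omega_{jkl}(c_kc_l-\hat c_k\hat c_l)+iza(e_j).
\]
Here $e_j-\partial_j$ and the connection coefficients $\omega_{jkl}$ vanish at $z=0$, so $\nabla_j=O_G(0)$. The Weitzenb\"ock formula reads
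\begin{equation}\label{eq:weitz}
D^2=-\sum\big(\nabla_j^2-\nabla_{\nabla_je_j}\big)+\sum c_kc_lF_{kl}+\tfrac\kappa4 .
\end{equation}
The twisting curvature $F_{kl}$ has Clifford degree $0$ and commutes with the $c_j$. It vanishes at $z=0$, as do $\nabla_je_j$ and the scalar curvature $\kappa$. Hence $D^2=\Delta_0+P$, where $\Delta_0$ is the scalar Euclidean Laplacian and $P=O_G(0)$ has compactly supported coefficients and no constant term in $z$.

Let $Q_0=(\Delta_0+\partial_t)^{-1}$. By Duhamel's formula the Taylor series of the heat kernel is the kernel $K_Q(x,y,t)$ of
\[
Q=(D^2+\partial_t)^{-1}=\sum_{p\ge0}(-1)^pQ_0(PQ_0)^p .
\]
Each coefficient of this series is a finite sum of Volterra operators, whose kernels are smooth and have Gaussian decay for $t>0$. Since $Q=O_G(0)$, the first claim follows.

The same count only gives $DQ=O_G(1)$. To gain two orders let $\zeta=\sum(x_k-y_k)c_k$. The commutator of $c_kc_l$ with a generator $c_j$ has Clifford degree at most $1$. Therefore $[\nabla_j,c_k]=O_G(-1)$ and $[\nabla_j,\zeta]=c_j+O_G(-1)$, and~(\ref{eq:weitz}) gives
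\[
[D^2,\zeta]=-2D+Z,\qquad Z=O_G(-1).
\]
It follows that $[Q,\zeta]=2QDQ-QZQ$. The kernel of $[Q,\zeta]$ vanishes at $(y,y)$ because $\zeta(y)=0$. The kernel of $QDQ=DQ^2$ is that of $tDe^{-tD^2}$. Thus
\[
2t\,(De^{-tD^2})(y,y)=K_{QZQ}(y,y,t)=O_G(-1).\qedhere
\]
\end{proof}

\begin{remark}
The second claim is a version, for this filtration, of the cancellation found by Bismut and Freed~\cite{BF} in their proof of the local regularity of the eta function.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:main-estimate}]
By dilation we may take $s=1$. Fix $f$ and $b$ supported in $B(0,1)$ with $|f|,|b|\le1$. Let $\mathcal F(\bd)$ be $\int f\rho_1$ or, if $n$ is even, $\int b\wedge\vartheta_1$. It is enough to bound $\mathcal F$ independently of $f$ and $b$.

Consider first $\bd=z(\gamma,a)$ as above. By Lemma~\ref{lem:orders} and~(\ref{eq:trace}), the functions
\[
\tr\big(\Gamma e^{-tD^2}(y,y)\big),\qquad \tr\big(\Gamma c(b)(De^{-tD^2})(y,y)\big)
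\]
vanish to order $n/2$ at $z=0$ when $n$ is even. When $n$ is odd, $\tr(\Gamma(De^{-tD^2})(y,y))$ vanishes to order $(n+1)/2$. In each case the order is $N$.

Each Taylor coefficient of $\chi(D)(y,y)$ is a continuous linear function of $\chi\in\mathcal S(\R)$. This follows from elliptic regularity and Duhamel's formula, by which $\partial_z^le^{iuD}:H^{p+l}\to H^p$ has norm $O((1+|u|)^l)$. The closed span of the functions $e^{-tx^2}$ contains their $t$-derivatives, hence the even Hermite functions, hence all even Schwartz functions. Likewise the functions $xe^{-tx^2}$ span the odd ones. Therefore $\mathcal F(z(\gamma,a))=O(z^N)$. By polarization, the derivatives of $\mathcal F$ at $0$ of order $<N$ vanish in all smooth compactly supported directions.

Now extend the data by zero and transplant them to a fixed large flat torus. By Lemma~\ref{lem:smooth} the derivative of order $N$ of $\mathcal F$ is bounded on $\{\|\bd\|_1\le\frac12\}$. Taylor's formula then gives
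\[
|\mathcal F(\bd)-\mathcal F(\bd')|\le C\eps^{N-1}\|\bd-\bd'\|_1
\]
for smooth compactly supported data. Mollification does not increase these norms, so part 2) of Lemma~\ref{lem:smooth} extends the inequality to measurable data. Taking $\bd'=0$ gives the first estimate in~(\ref{eq:main-estimate}).
\end{proof}

\section{The $L$-cycles of a piecewise flat manifold}\label{sec:cheeger}

In this section we recall Cheeger's cycles and express them in terms of the forms $\rho_s$.

\begin{definition}
A $(\Theta,h,\eps)$-approximation of $(M,g)$ is a simplicial complex $K$ with a piecewise flat metric $g_K$, together with a homeomorphism $|K|\to M$ which is smooth on each closed simplex, such that:\smallskip

- every $n$-simplex has diameter at most $h$ and contains a ball of radius $\Theta h$;\smallskip

- on every $n$-simplex we have $|g_K-g|\le\eps$.
\end{definition}

\begin{example}\label{ex:regge}
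As in~\cite{CMS}, take a fat triangulation of small mesh $h$ and give each edge the geodesic distance between its ends as length. Parametrize the simplices by Riemannian barycentric coordinates (see~\cite{DVW} for such triangulations). Then we can take $\eps=O(h^2)$. Indeed, in normal coordinates dilated by $1/h$ the metric is $\delta+O(h^2)$ with all its derivatives, and both the squared distances and the barycentric coordinates depend smoothly on the metric (see also~\cite{DGW}).
\end{example}

From now on $K$ is such an approximation with $h^2\le\eps\le\eps_0$, and we identify $|K|$ with $M$. The small number $\eps_0$ and the constants $c$, $C$ depend only on $(M,g)$ and $\Theta$. There are $O(h^{-n})$ simplices, and each of them meets boundedly many others.

Let $\sigma$ be an oriented $j$-simplex, $\langle\sigma\rangle$ its affine span and $N_\sigma$ its normal cone, i.e. the metric cone over the piecewise spherical link $\Lk\sigma$. The open star of $\sigma$ is isometric to an open subset of $\langle\sigma\rangle\times N_\sigma$. This orients $N_\sigma$. We write $(x,w)$ for the points of the product and $|w|$ for the distance to the apex. The open star is the set where the barycentric coordinates of the vertices of $\sigma$ are positive, and these coordinates are $C/h$-Lipschitz. So there is a constant $A_0$ with the following properties.\smallskip

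(a) If a point is within $r\le h/A_0$ of two simplices, then they meet and the point is within $A_0r$ of their intersection. The same holds in $\langle\sigma\rangle$ for two faces of $\sigma$.\smallskip

(b) If $|w|\ge A_0s$, the ball $B(w,3s)$ of $N_\sigma$ lies in the open star of a ray, so it splits off a line. The same holds for a ball $B(y,3s)$ of $|K|$ when $y$ is at distance at least $A_0s$ from the vertices.\smallskip

At an interior point $x$ of $\sigma$ the differentials of $|K|\to M$ form a piecewise linear homeomorphism $\R^j\times N_\sigma\to T_xM$. Dividing by $\R^j$ we get:\smallskip

(c) The cone $N_\sigma$ is isometric to $\R^{n-j}$ with a measurable metric within $C\eps$ of $\delta$.\smallskip

Cheeger works with $L^2$ forms on the complement of the skeleton of codimension $2$. This skeleton has zero capacity, so his operators are those of Section~\ref{sec:signature}. We use two of his results.

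\begin{theorem}[{\cite[\S6 and \S9]{Ch}}]\label{thm:cheeger}
1) Let $\sigma$ have codimension $4k>0$, and let $D$ be the operator of $N_\sigma$ with $a=0$. Then the eta invariant of the signature operator of the link is given, for every $t>0$, by
\begin{equation}\label{eq:cone}
\eta(\Lk\sigma)=\int_{N_\sigma}\tr\big(\Gamma e^{-tD^2}(w,w)\big)\,dw .
\end{equation}

2) The chain $c_k(K)=\sum_{\operatorname{codim}\sigma=4k}\eta(\Lk\sigma)\,\sigma$ is a cycle.
\end{theorem}

Formula~(\ref{eq:cone}) fixes our sign convention. We put $\eta_\sigma=\eta(\Lk\sigma)$ if the codimension is a positive multiple of $4$, $\eta_\sigma=1$ for positively oriented $n$-simplices, and $\eta_\sigma=0$ otherwise. In codimension $4k+2$ the integral in~(\ref{eq:cone}) is also zero, because it is real while $\Gamma$ is imaginary and $e^{-tD^2}$ is real.

\begin{lemma}\label{lem:product}
Let $X=\R^p\times N_\sigma$ have even dimension. Let $a$ be a smooth compactly supported real $1$-form on $\R^p$, pulled back to $X$. Then for every bounded compactly supported function $f$ on $\R^p$,
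\[
\int_Xf\rho_s^X=\eta_\sigma\int_{\R^p}f\rho_s^{\R^p}.
\]
\end{lemma}
\begin{proof}
We prove the identity for $\rho[\chi]$ with $\chi$ any even Schwartz function. For $\chi=e^{-tx^2}$ the heat operator of $X$ is the tensor product of those of the factors. If $p$ is even, the same is true of $\Gamma$, and we apply~(\ref{eq:cone}). If $p$ is odd, so is $\dim N_\sigma$. Then the heat operator preserves the degree of a form along $N_\sigma$ while $\Gamma$ changes it, and both sides vanish. As the Gaussians span the even Schwartz functions, it remains to see that both sides are continuous in $\chi$.

Let $m=\dim X$ and let $U$ be a unit ball. Choose a Schwartz function $\chi_0\ge1_{[-1,1]}$ with compactly supported Fourier transform. Lemma~\ref{lem:smooth}, applied at the scale $1/\mu$, gives $\Tr(1_U\chi_0(D/\mu)1_U)=O(\mu^m)$ as $\mu\to\infty$. Hence $1_U(1+D^2)^{-m}1_U$ is trace class, and
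\[
\int_U|\rho[\chi]|\le C'\sup_x\,(1+x^2)^m|\chi(x)|
\]
with $C'$ independent of $U$. The same holds on $\R^p$. By a partition of unity write $\chi=\sum_{l\ge1}\chi_l$, with $\chi_l$ even and $\hat\chi_l$ supported in $\{l-2\le|u|\le l\}$. The suprema for $\chi_l$ decrease rapidly with $l$, with bounds given by Schwartz seminorms of $\chi$. By (b) and Lemma~\ref{lem:basic}, $\rho[\chi_l]$ is supported in $\{|w|\le A_0l\}$. Summing over $l$ gives the continuity.
\end{proof}

\begin{proposition}\label{prop:size}
If $\sigma$ has codimension $4k$, then $|\eta_\sigma|\le C\eps^{2k}$.
\end{proposition}
\begin{proof}
Lemma~\ref{lem:product} with $p=0$ gives $\eta_\sigma=\int_{N_\sigma}\rho_1$. The integrand is supported in $\{|w|\le A_0\}$. Cover this set by unit balls and apply (c) and Theorem~\ref{thm:main-estimate}.
\end{proof}

\section{Convergence of the $L$-cycles}\label{sec:cycles}

In this section we compare the cycle $c_k(K)$, regarded as a current on $M$, with the Hirzebruch form of $g$.

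\begin{theorem}\label{thm:cycles}
Let $(M^n,g)$ be a closed oriented Riemannian manifold and let $\Theta>0$. There are $\eps_0,C>0$ such that, for every $(\Theta,h,\eps)$-approximation $K$ with $h^2\le\eps\le\eps_0$ and every Lipschitz form $\varphi$ of degree $n-4k$,
\begin{equation}
\Big|\int_{c_k(K)}\varphi-\int_ML_k(R)\wedge\varphi\Big|\le C\,\eps^{2k}h^{1-4k}\,\|\varphi\|_{\mathrm{Lip}} .
\end{equation}
In particular, the error is $O(h)$ for the approximations of Example~\ref{ex:regge}.
\end{theorem}

We shall produce test forms by twisting with a connection. To make the connection compatible with the product structure near each simplex we need the following maps. We let $\pi_\tau$ denote the orthogonal projection onto $\langle\tau\rangle$, and $x_\sigma$ the barycenter of $\sigma$.

\begin{lemma}\label{lem:collar}
There are $c_1>0$ and smooth maps $\Phi_\sigma$, from the $c_1h$-neighborhood of $\sigma$ in $\langle\sigma\rangle$ to $\sigma$, such that $|d\Phi_\sigma|\le C$ and
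\begin{equation}\label{eq:collar}
\Phi_\sigma=\Phi_\tau\circ\pi_\tau\quad\text{on the $c_1h$-neighborhood of each face $\tau$ of $\sigma$.}
\end{equation}
\end{lemma}
\begin{proof}
We argue by induction on $\dim\sigma$, decreasing $c_1$ at each step. Let $y$ be within $c_1h/A_0$ of two proper faces $\tau$ and $\tau'$. By (a) it is within $c_1h$ of $\tau''=\tau\cap\tau'$, and so is $\pi_\tau y$. Hence $\Phi_\tau\pi_\tau y=\Phi_{\tau''}\pi_{\tau''}y$, and likewise for $\tau'$. Thus~(\ref{eq:collar}) defines a smooth map $\Phi_\partial$ with values in $\sigma$ on the $c_1h/A_0$-neighborhood of $\partial\sigma$. Take a smooth function $0\le\nu\le1$ supported there, equal to $1$ on the neighborhood of half that radius, and with $|d\nu|\le C/h$. Then $\Phi_\sigma=\nu\Phi_\partial+(1-\nu)x_\sigma$ has the required properties.
\end{proof}

These maps fit together into a map $\Phi:|K|\to|K|$ which sends each simplex into itself. Put $\lambda=\eps/h^2\ge1$ and, for a Lipschitz function $f$,
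\[
\mathcal E(f)=\eps^{n/2}\,h\sum_{\dim\Delta=n}\ \sup_\Delta|df|\ \le\ Ch\lambda^{n/2}\|df\|_\infty .
\]
The theorem will follow from the next statement.

\begin{proposition}\label{prop:twisted}
Assume that $n$ is even. Let $a$ be a smooth real $1$-form on $M$ with $|da|\le\lambda$, and set $\omega=-\frac1\pi da$. Then
\begin{equation}\label{eq:twisted}
\Big|\sum_\sigma\eta_\sigma\int_\sigma fe^\omega-\int_MfL(R)\wedge e^\omega\Big|\le C\,\mathcal E(f).
\end{equation}
\end{proposition}
\begin{proof}
We work at the scale $s=c_2h$, where the small constant $c_2$ is chosen in Step 3. The sign $\approx$ means equality up to $C\mathcal E(f)$.\smallskip

\emph{Step 1: the smooth data.} For $u\le s$, in normal coordinates and radial gauge the data $(g,a)$ have $\|\bd\|_u\le C\lambda u^2$. By Theorem~\ref{thm:main-estimate} the integral of $|\vartheta_u|$ over a ball of radius $u$ is at most $C\lambda^{n/2}u^n$. Its integral over an $n$-simplex is therefore at most $C\eps^{n/2}$. Integrating $\partial_u\int f\rho_u=-\int df\wedge\vartheta_u$ over $(0,s)$ and using part 4) of Lemma~\ref{lem:basic}, we get
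\begin{equation}\label{eq:step1}
\int_MfL(R)\wedge e^\omega\approx\int_Mf\rho_s(g,a).
\end{equation}

\emph{Step 2: changing the data one simplex at a time.} The linear homotopy from the identity to $\Phi$ gives $\Phi^*a=a+\alpha+d\xi$, where $\xi$ is Lipschitz and $|\alpha|\le Ch\lambda$. So $(g_K,\Phi^*a)$ is gauge equivalent to $(g_K,a+\alpha)$. Number the $n$-simplices $\Delta_1,\Delta_2,\dots$. Let $\bd_i$ be the data equal to $(g_K,a+\alpha)$ on the first $i$ simplices and to $(g,a)$ on the others.

In normal coordinates and in the radial gauge of $a$ we have $\|\bd_i\|_s\le C\eps$ on every ball of radius $4s$. By Theorem~\ref{thm:main-estimate}, $\rho_s(\bd_i)$ has mass at most $C\eps^{n/2}$ on each $n$-simplex. By Lemma~\ref{lem:basic} the difference $\rho_s(\bd_i)-\rho_s(\bd_{i-1})$ is supported within $3s$ of $\Delta_i$ and has \emph{total integral zero}. When we integrate $f$ against it we may therefore subtract the constant $f(x_{\Delta_i})$. The result is bounded by $C\eps^{n/2}$ times the oscillation of $f$ on the support. Summing over $i$ gives
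\begin{equation}\label{eq:step2}
\int_Mf\rho_s(g,a)\approx\int_Mf\rho_s^K,\qquad \rho_s^K:=\rho_s(g_K,\Phi^*a).
\end{equation}
Moreover $\rho_s^K$ has mass at most $C\eps^{n/2}$ on each $n$-simplex.\smallskip

\emph{Step 3: the piecewise flat data.} Let $r_j=A^{n+1-j}s$, where $A\ge A_0$ is a large constant. We then take $c_2$ so small that $r_0$ is small compared with $c_1h$. For a $j$-simplex $\sigma$, let $W_\sigma$ be the set of points which are within $r_j$ of $\sigma$ but not within $r_i$ of any simplex of dimension $i<j$. By (a) these sets form a partition of $|K|$.

Let $a_\sigma=\Phi_\sigma^*a$. This is a smooth form near $\sigma$ in $\langle\sigma\rangle$, with $|da_\sigma|\le C\lambda$. A point $y\in W_\sigma$ is within $r_j$ of $\sigma$ and at distance more than $Ar_j$ from $\partial\sigma$. For large $A$ the ball $B(y,3s)$ thus lies in the open star of $\sigma$, and $y$ corresponds to a point of $\sigma\times N_\sigma$. By~(\ref{eq:collar}) we have $\Phi^*a=\pi_\sigma^*a_\sigma$ on this ball. Hence on $W_\sigma$ the form $\rho_s^K$ agrees with the form $\rho_s^X$ of the product $X=\langle\sigma\rangle\times N_\sigma$ with the connection $a_\sigma$, cut off away from $\sigma$.

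On $\sigma\times N_\sigma$ the form $\rho_s^X$ vanishes unless $|w|\le A_0s$ and $d(x,\partial\sigma)\ge c_1h/2$. Indeed, elsewhere the ball of radius $3s$ splits off a line, by (b) or by~(\ref{eq:collar}). The remaining set is contained in $W_\sigma$, since it is at distance at least $ch$ from all simplices of lower dimension. Lemma~\ref{lem:product} now gives $\int_{W_\sigma}\rho_s^K=\eta_\sigma\int_\sigma\rho_s^\sigma$, where $\rho_s^\sigma$ is the form of the flat space $\langle\sigma\rangle$ with the connection $a_\sigma$. As $W_\sigma$ is within $Ch$ of $x_\sigma$, we obtain
\begin{equation}\label{eq:step3}
\int_Mf\rho_s^K\approx\sum_\sigma\eta_\sigma f(x_\sigma)\int_\sigma\rho_s^\sigma .
\end{equation}

\emph{Step 4: the boundary terms.} Only simplices of even dimension $j$ contribute. For $j=0$ we have $\rho_s^\sigma=1$. Let $j>0$. The map $\Phi$ has degree one on $(\sigma,\partial\sigma)$, so $\int_\sigma\Phi^*e^\omega=\int_\sigma e^\omega$. By parts 3) and 4) of Lemma~\ref{lem:basic} and Stokes' formula,
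\[
\int_\sigma\rho_s^\sigma=\int_\sigma e^\omega+\sum_\tau[\sigma:\tau]\,e(\tau),\qquad e(\tau)=\int_0^s\Big(\int_\tau\vartheta_u^\sigma\Big)du .
\]
Here $\tau$ runs over the $(j-1)$-faces and $[\sigma:\tau]$ is the incidence number.

Near $\tau$ we have $a_\sigma=\pi_\tau^*a_\tau$. So $\vartheta_u^\sigma$ is computed there in the model $\R\times\langle\tau\rangle$, and by naturality $e(\tau)$ does not depend on $\sigma$. Also $\vartheta_u^\sigma$ is invariant under translations normal to $\tau$. Covering the $u$-neighborhood of $\tau$ by balls of radius $u$ and applying Theorem~\ref{thm:main-estimate}, we find
\[
u\int_\tau|\vartheta_u^\sigma|\le C(h/u)^{j-1}(\lambda u^2)^{j/2}.
\]
Hence $|e(\tau)|\le C\eps^{j/2}$. Since $\sum\eta_\sigma\sigma$ is a cycle, we have
\[
\sum_{\sigma,\tau}\eta_\sigma f(x_\sigma)[\sigma:\tau]e(\tau)=\sum_{\sigma,\tau}\eta_\sigma[\sigma:\tau]e(\tau)\big(f(x_\sigma)-f(x_\tau)\big).
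\]
By Proposition~\ref{prop:size} we have $|\eta_\sigma e(\tau)|\le C\eps^{n/2}$, so this sum is $\approx0$. Similarly $|\eta_\sigma|\int_\sigma|\omega^{j/2}|\le C\eps^{n/2}$. Therefore
\[
\sum_\sigma\eta_\sigma f(x_\sigma)\int_\sigma\rho_s^\sigma\approx\sum_\sigma\eta_\sigma f(x_\sigma)\int_\sigma e^\omega\approx\sum_\sigma\eta_\sigma\int_\sigma fe^\omega .
\]
Together with~(\ref{eq:step1})--(\ref{eq:step3}) this proves~(\ref{eq:twisted}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cycles}]
Let $n$ be even and write $n-4k=2l$. Fix a smooth real $1$-form $a_0$ with $|da_0|\le1$, and apply Proposition~\ref{prop:twisted} to $a=v\lambda a_0$ with $0\le v\le1$. The difference in~(\ref{eq:twisted}) is a polynomial in $v$ of degree at most $n/2$, so each of its coefficients is bounded by $C\mathcal E(f)$. The coefficient of $v^l$ gives
\[
\Big|\int_{c_k(K)}f(da_0)^l-\int_ML_k(R)\wedge f(da_0)^l\Big|\le Ch\lambda^{2k}\|df\|_\infty ,
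\]
and $h\lambda^{2k}=\eps^{2k}h^{1-4k}$. In a chart we have $(da_0)^l=l!\,dx^{i_1}\wedge\dots\wedge dx^{i_{2l}}$ for $a_0=\sum_qx^{i_{2q-1}}dx^{i_{2q}}$. By a partition of unity, $\varphi$ is thus a finite sum of forms $f(da_0)^l$, where the forms $a_0$ are independent of $\varphi$ and $\|df\|_\infty\le C\|\varphi\|_{\mathrm{Lip}}$. This proves the even case.

If $n$ is odd, cut the unit circle into arcs $I$ of length comparable to $h$. Triangulate the prisms $\sigma\times I$ by means of an ordering of the vertices. This gives a $(\Theta',2h,4\eps)$-approximation of $M\times S^1$, with $\Theta'$ depending only on $\Theta$ and $n$. A simplex which has full dimension in a cell $\sigma\times I$ has normal cone $N_\sigma$. The normal cone of any other simplex splits off a line, so its coefficient vanishes. Hence the $L$-cycle of the product is the current $c_k(K)\times S^1$. It remains to apply the even case to the product of $\varphi$ with the length form of the circle.
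\end{proof}

\begin{remark}
For $\eps=O(h^2)$, Proposition~\ref{prop:size} shows that the cycles have bounded mass. They therefore converge against all continuous forms, i.e. as measures. If $n=4k$ and $U\subset M$ is a smooth domain, then moreover
\[
\sum_{v\in U}\eta(\Lk v)=\int_UL_k(R)+O(h).
\]
To see this, apply Proposition~\ref{prop:twisted} with $a=0$ to a function $0\le f\le1$ which has $|df|\le1/h$ and equals $1_U$ outside the $h$-neighborhood of $\partial U$. That neighborhood meets $O(h^{1-n})$ simplices.
\end{remark}

\section{Convergence of the eta invariant}\label{sec:eta}

In this section $n=4k-1$ and $a=0$. The operator $\Gamma D$ preserves the parity of forms, and its even and odd parts are conjugate. Up to sign the even part is the operator of Atiyah, Patodi and Singer~\cite{APS}. Its eta function is thus $\eta(z)=\frac12\Tr(\Gamma D|D|^{-z-1})$. Put $H(s)=\int_M\rho_s=\Tr(\Gamma\psi(sD))$. For $\operatorname{Re}z$ large we have
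\[
\int_0^\infty s^{z-1}H(s)\,ds=2\eta(z)\int_0^\infty x^{z-1}\psi(x)\,dx .
\]
So if $H(s)=O(s)$ as $s\to0$, the eta function is regular at the origin, and its value there is
\begin{equation}\label{eq:eta}
\eta=\int_0^\infty H(s)\,\frac{ds}s .
\end{equation}

\begin{theorem}\label{thm:eta}
Let $(M,g)$ be a closed oriented Riemannian manifold of dimension $4k-1$ and let $\Theta>0$. There are $\eps_0,C>0$ such that, for every $(\Theta,h,\eps)$-approximation $K$ with $h^2\le\eps\le\eps_0$,
\begin{equation}
|\eta(M,g_K)-\eta(M,g)|\le C\,\eps^{2k}h^{1-4k}.
\end{equation}
In particular, the error is $O(h)$ for the approximations of Example~\ref{ex:regge}.
\end{theorem}

Let $H_g$ and $H_K$ be the functions $H$ of the two metrics. The small scales of the piecewise flat metric are handled by a separation of variables on cones, as in~\cite{Ch}.

\begin{lemma}\label{lem:small}
We have $H_K(s)=0$ for $s\le ch$.
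\end{lemma}
\begin{proof}
By (b) and Lemma~\ref{lem:basic}, $\rho_s$ is supported within $A_0s$ of the vertices. For $s\le ch$ it agrees near a vertex $v$ with the form of the cone $N_v$. It is enough to show that $\Tr(\Gamma f(r)\psi(sD))=0$ on $N_v$ for every compactly supported function $f$ of $r=|w|$.

The link is a sphere of dimension $2m$, with $m=2k-1$. Let $\mathcal F_p$ be the sum of its spaces of coexact $p$-forms and exact $(p+1)$-forms, and let $\mathcal H_p$ be its space of harmonic $p$-forms. Write a form on the cone as $\alpha(r)+dr\wedge\beta(r)$. Requiring $\alpha(r)$ and $\beta(r)$ to lie in one of these spaces gives a finite orthogonal decomposition of the $L^2$ forms on $N_v$. Its projections commute with $f(r)$ and with $d$, the apex being removable. Hence they commute with $\psi(sD)$.

On the other hand, $\Gamma$ exchanges the summands of $\mathcal F_p$ and $\mathcal F_{2m-1-p}$, and those of $\mathcal H_p$ and $\mathcal H_{2m-p}$. As $p\ne2m-1-p$ and $\mathcal H_m=0$, it preserves no nonzero summand. So the trace vanishes.
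\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eta}]
Here $N=2k$. Fix a small $s_0>0$ depending only on $(M,g)$. For $s\le s_0$ we cover $M$ by $O(s^{-n})$ balls of radius $s$ and apply Theorem~\ref{thm:main-estimate} in normal coordinates. This gives
\[
|H_g(s)|\le Cs^{-n}s^{4k}=Cs,\qquad |H_K(s)-H_g(s)|\le Cs^{-n}(s^2+\eps)^{2k-1}\eps .
\]
By the first estimate and Lemma~\ref{lem:small}, formula~(\ref{eq:eta}) holds for both metrics. We split the integral into three ranges.

The range $s\le ch$ contributes $O(h)$ for $g$ and nothing for $g_K$.

For $ch\le s\le s_0$ we have $s^2+\eps\le C\lambda s^2$, where $\lambda=\eps/h^2$. So $|H_K(s)-H_g(s)|\le C\lambda^{2k}h^2/s$, and this range contributes at most $C\lambda^{2k}h$ to the difference.

The range $s\ge s_0$ gives $\Tr(\Gamma\Psi(D))$, where $\Psi(x)=\int_{s_0}^\infty\psi(sx)\frac{ds}s$. This function vanishes at $0$, and away from $0$ it is smooth and rapidly decreasing with all its derivatives. By part 3) of Lemma~\ref{lem:smooth} we may replace it by a fixed Schwartz function. By part 1) the values for $g_K$ and $g$ then differ by $O(\eps)$.

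As $h$ and $\eps$ are both at most $\lambda^{2k}h=\eps^{2k}h^{1-4k}$, the theorem follows.
\end{proof}

\end{document}
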